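\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\oC}{\overline{C}}
\newcommand{\oO}{\overline{O}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BK}{{\mathbb K}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BT}{{\mathbb T}}
\newcommand{\BV}{{\mathbb V}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
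\DeclareMathOperator{\supp}{supp}
\begin{document}
\title{Tensor ideals of tilting modules at an arbitrary root of unity.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}
Fix a simple complex Lie algebra $\fg$ with root system $R$, positive roots $R_+$, weight lattice $X$, dominant weights $X_+$, Weyl group $W_f$ and Coxeter number $h$. Put $\rho=\frac12\sum_{\alpha\in R_+}\alpha$ and $d_\alpha=(\alpha,\alpha)/2$, where $d_\alpha=1$ for short roots.

Let $q\in\BC$ be {\em any} root of unity. Write $\ell$ for the order of $q^2$ and $\ell_\alpha$ for the order of $q^{2d_\alpha}$. The reflections of $X_\BR$ in the hyperplanes
$$
\langle\xi,\alpha^\vee\rangle=m,\qquad \alpha\in R_+,\quad m\in\ell_\alpha\BZ,
$$
generate an affine Weyl group $W$. Let $C$ be the dominant alcove with $0\in\oC$, and let $W^f$ consist of those $w$ for which $wC$ is dominant. We have $W=W_f\ltimes\BZ R_q$, where the root system $R_q=\{\ell_\alpha\alpha\}$ is isomorphic to $R$ or to $R^\vee$. Let $G$ be the adjoint group with root system $R_q$ and let $\cN$ be its nilpotent cone. Lusztig's bijection between two-sided cells and nilpotent orbits attaches to each $w\in W$ an orbit $O_w\subset\cN$.

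Let $\cC$ be the category of finite dimensional $X$-graded modules of type {\bf 1} over Lusztig's quantum group $U_q$. Let $\cQ\subset\cC$ be the subcategory of tilting modules, with indecomposable objects $Q(\lambda)$, $\lambda\in X_+$. A {\em tensor ideal} of $\cQ$ is a full additive subcategory stable under direct summands and under tensoring with objects of $\cQ$.

V.~Ostrik \cite{O} described these ideals by means of right cells, under the assumption
\begin{equation}
\mbox{the order of $q$ is odd, greater than $h$, and prime to $3$ in type $G_2$.}\tag{$*$}
\end{equation}
By a theorem of R.~Bezrukavnikov \cite{B2}, they then correspond to closed $G$-stable subsets of $\cN$. The classification was later extended to the whole of $\cC$ by B.~Boe, J.~Kujawa and D.~Nakano \cite{BKN} and J.~Gruber \cite{Gr} (see also \cite{Co}). It was extended to prime ideals of morphisms by K.~Coulembier, P.~Etingof and V.~Ostrik \cite{CEO}. All these results assume $(*)$.

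We remove the assumption completely. For $\lambda\in X_+$ let $w(\lambda+\rho)\in W^f$ be the longest $w\in W$ with $\lambda+\rho\in w\oC$, and put $O(\lambda)=O_{w(\lambda+\rho)}$. For a closed $G$-stable subset $Z\subset\cN$ let $\cQ_Z$ consist of the direct sums of modules $Q(\lambda)$ with $O(\lambda)\subset Z$. Finally, let $O_q$ be the orbit attached to the longest element of the stabilizer of the point $W\rho\cap\oC$. Its dimension is the number of roots $\alpha$ such that $\ell_\alpha$ does not divide $\langle\rho,\alpha^\vee\rangle$.

\medskip
{\bf Main Theorem.} {\em Let $q$ be an arbitrary root of unity.}

(i) {\em $Q(\mu)$ is a direct summand of $Q(\lambda)\otimes T$ for some $T\in\cQ$ if and only if $w(\mu+\rho)\le_Rw(\lambda+\rho)$, that is, if and only if $O(\mu)\subset\overline{O(\lambda)}$.}

(ii) {\em The map $Z\mapsto\cQ_Z$ is a bijection from the closed $G$-stable subsets of $\oO_q$ to the tensor ideals of $\cQ$.}

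(iii) {\em The map $Z\mapsto K^b(\cQ_Z)$ is a bijection from the same set to the thick triangulated tensor ideals of $D^b(\cC)=K^b(\cQ)$. In particular, every such ideal is generated by tilting modules.}

(iv) {\em The prime tensor ideals of morphisms in $\cQ$ are in bijection with the orbits contained in $\oO_q$.}
\medskip

Under $(*)$ we have $\oO_q=\cN$. For $\fg=\mathfrak{sl}_n$ the variety $\oO_q$ consists of the matrices $e$ with $e^\ell=0$. For $\fg=\mathfrak{so}_{2n+1}$ and even $\ell$, the orbits that occur are those of $\mathfrak{sp}_{2n}$. For $\fg$ of type $E_8$ and $q=\sqrt{-1}$, the orbit $O_q$ is $4A_1$, of dimension $128$, and the nonzero tensor ideals form a chain with five members.

There are two obstacles to extending the proof in \cite{O}. First, it rests on W.~Soergel's character formula \cite{So}, which was obtained through the Kazhdan--Lusztig equivalence and inherits its restrictions on $\ell$ (see \cite{T}). In Section 3 we show that a block of $\cQ$ does not change when the alcove picture is rescaled. This reduces the characters to the case $(*)$. Second, for small $\ell$ there are no regular weights, hence no wall-crossing functors with which to generate the right order. In Section 4 we replace them by galleries in a finer alcove decomposition. Parts (iii) and (iv) need a further argument, given in Section 5, because the equivalences of blocks are not tensor functors. The known results under $(*)$ serve as input throughout. We do not classify the non-prime ideals of morphisms.

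Several ideas come from earlier work. The hybrid quantum group of Section 3 is due to D.~Gaitsgory \cite{Ga}. Its category $\mathcal O$ was studied at odd roots of unity by Q.~Situ \cite{Si} and I.~Losev \cite{Lo}, and the latter also uses a full embedding of deformed modules with Verma flags. Comparing deformed categories in codimension one is the method of \cite{AJS} and of P.~Fiebig \cite{F}, whose argument is adapted in \ref{image}. The functor $\BV$ is a Whittaker functor in the spirit of \cite{Se}, built from a homomorphism due to B.~Feigin. Section 5 uses the maximal ideals of morphisms and the Duflo objects of \cite{CEO}, and tensor nilpotence as in P.~Balmer's paper \cite{Ba}. The orbit attached to the stabilizer of the vacuum weight was studied, in connection with vertex algebras, by P.~Shan, W.~Yan and Q.~Zhao \cite{SYZ}.

\section{Preliminaries.}

\subsection{}\label{basic}
From now on weights are shifted by $\rho$. Put $X_{++}=X_++\rho$ and $Q_z=Q(z-\rho)$. For $x\in\oC$ let $W_x$ be its stabilizer, with longest element $w_x$. For any $z\in X$ let $w(z)$ be the longest $w$ with $z\in w\oC$. Then
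$$
z\in X_{++}\iff w(z)\in W^f.
$$
Indeed, all alcoves around a point of $X_{++}$ are dominant. Conversely, if $w(z)\in W^f$, then no simple reflection $s\in W_f$ fixes $z$, since $sw(z)$ is longer than $w(z)$.

The following facts hold for every $q$; see \cite{An}, \cite{AP} and \cite[Ch.~27, 32]{L2}. The category $\cQ$ is a rigid braided monoidal subcategory of $\cC$, and $K^b(\cQ)\cong D^b(\cC)$. The characters $\ch Q_z$ form a basis of $\BZ[X]^{W_f}$. There is a contravariant duality which is compatible with tensor products and fixes each $Q_z$. Finally,
$$
\cQ=\bigoplus_{x\in\oC\cap X}\cQ(x),
$$
where the {\em block} $\cQ(x)$ consists of the sums of $Q_z$ with $z\in Wx$.

\subsection{}\label{lift}
Let $A=\BC[[\hbar]]$, and let $U_A$ be Lusztig's form with parameter $v=qe^\hbar$. A {\em lattice} is a graded $U_A$-module of type {\bf 1}, free of finite rank over $A$. Let $\nabla_z$ be the dual Weyl lattice of highest weight $z-\rho$. Let $\cG(x)$ be the exact category of lattices filtered by the $\nabla_z$, $z\in Wx\cap X_{++}$. Its projective objects are the tilting lattices, and reducing their $\Hom$-modules modulo $\hbar$ gives $\cQ(x)$ (cf.\ \cite[II.B, II.E, II.H]{J1}).

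We shall use the universal property of Weyl modules over an arbitrary base ring \cite[\S31.2]{L2}. It says that a nonzero vector of weight $\lambda$ in an integrable module, killed by all $E_i^{(a)}$ with $a>0$, has $\lambda$ dominant and generates a quotient of the Weyl module. The case $\lambda=0$ shows that a graded $A$-linear map from a lattice to an integrable module is $U_A$-linear as soon as it commutes with all $E_i^{(a)}$.

\subsection{}\label{KL}
Let $c_w=\sum_yP_{y,w}(1)y$ be the Kazhdan--Lusztig basis of $\BZ[W]$; see \cite{KL}, \cite{L1}. Its structure constants are nonnegative. We have $c_ws=c_w$ if $ws<w$, and similarly on the left. In particular $c_s=1+s$, $c_{w_x}=\sum_{u\in W_x}u$, and $\BZ[W]c_{w_x}$ is spanned by the $c_w$ with $w$ longest in $wW_x$. The relation $w'\le_Rw$ means that $c_{w'}$ occurs in some product $c_wc_{s_1}\cdots c_{s_k}$ with $s_i$ simple.

Let $W$ act on $\BZ[X]$ by $we^z=e^{wz}$. Define a linear map $\chi:\BZ[X]\to\BZ[X]^{W_f}$ by
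$$
\chi(e^z)=\frac{\sum_{u\in W_f}\det(u)e^{uz}}{\sum_{u\in W_f}\det(u)e^{u\rho}}.
$$
Both $\chi$ and the action of $W$ commute with multiplication by $\BZ[X]^{W_f}$. For $x\in\oC\cap X$ and $z\in Wx$ put
$$
b_z=|W_x|^{-1}c_{w(z)}e^x\in\BZ[X].
$$

{\bf Lemma.} (i) {\em For any $w\in W$ the element $c_we^x$ is a nonnegative combination of the $b_z$ with $w(z)\le_Rw$.}

(ii) {\em If $z\notin X_{++}$, then $\chi(b_z)=0$. If $z\in X_{++}$, then $\chi(b_z)$ is $\chi(e^z)$ plus a combination of lower Weyl characters.}

{\bf Proof.} For (i), write $c_we^x=|W_x|^{-1}c_wc_{w_x}e^x$. If $z\notin X_{++}$, then $w(z)$ has a left descent $s\in W_f$, so $sb_z=b_z$ and $\chi(b_z)=0$. The last claim holds because $y\le w$ in $W^f$ implies $yx\le wx$ in the dominance order. $\square$

\subsection{}\label{soergel}
{\bf Theorem} (\cite{So}). {\em Under $(*)$ we have $\ch Q_{w\rho}=\chi(b_{w\rho})$ for all $w\in W^f$.}

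\subsection{}\label{transl}
Suppose that the open alcove $C$ contains a point $x_0\in X$, and let $x\in\oC\cap X$. We then have translation functors $\theta$ from the block of $x_0$ to the block of $x$, and $\theta^*$ in the opposite direction. They are exact and biadjoint, and each is a direct summand of tensoring with a tilting module. On characters they act by
$$
\theta:\chi(e^{wx_0})\mapsto\chi(e^{wx}),\qquad
\theta^*:\chi(e^{wx})\mapsto\chi(wc_{w_x}e^{x_0}).
$$
The proofs in \cite[II.7]{J1} use only the linkage principle and the geometry of a reflection group, so they apply to any $q$; cf.\ \cite{AP}. Since $\theta\theta^*$ multiplies characters by $|W_x|$, the functor $\theta^*$ is faithful.

\section{Construction of equivalences between blocks.}

\subsection{}\label{rescale}
Let $(\fg',q')$ be a second pair of the same kind, and mark its data by primes. This section is devoted to the following result.

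{\bf Theorem.} {\em Let $\phi:X_\BR\to X'_\BR$ be a linear similarity. Suppose that it maps the dominant chamber onto the dominant chamber, and the reflection hyperplanes of $W$ onto those of $W'$. Let $x\in\oC\cap X$ satisfy $\phi x\in X'$. Then there is an equivalence $\cQ(x)\cong\cQ'(\phi x)$ which sends $Q_z$ to $Q'_{\phi z}$ and preserves the multiplicities in good filtrations.}

\subsection{}\label{hybrid}
Let $\mathbf U$ be the quantized enveloping algebra over $\BC(v)$, with generators $E_i,F_i,K_i^{\pm1}$, $1\le i\le n$. Put $v_\alpha=v^{d_\alpha}$. Let $U^+$ and $U^0$ be the $\BC[v^{\pm1}]$-algebras generated by the divided powers $E_i^{(a)}$ and by the $K_i^{\pm1}$ respectively. Let $\bar U^-\subset\mathbf U^-$ be the form dual to $U^+$ under the Drinfeld pairing.

A reduced expression for the longest element of $W_f$ gives root vectors $E_\alpha,F_\alpha$. Put $\bar F_\alpha=(v_\alpha-v_\alpha^{-1})F_\alpha$. The ordered products of the $E_\alpha^{(a)}$ form a basis of $U^+$. Up to units, the dual basis of $\bar U^-$ consists of the ordered monomials in the $\bar F_\alpha$ \cite[Ch.~8]{J2}. By the Levendorskii--Soibelman relations, the monomials in any interval of root vectors have the same span when written in the opposite order \cite{DP}.

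The pairing exchanges products and coproducts. The commutation rule of the Drinfeld double therefore shows that
$$
U^{hb}=\bar U^-\otimes U^0\otimes U^+
$$
is a subalgebra of Lusztig's form. This is the hybrid quantum group.

\subsection{}\label{O}
Let $S$ be the ring of formal power series on $X_\BC\times\BC$, with coordinates $(\tau,\hbar)$, and let $\BK$ be its field of fractions. We keep $v=qe^\hbar$, and identify $A$ with $S/(\tau)$. Order $X$ totally by means of a real linear form which is injective on $X$ and positive on $R_+$. In the rest of this section $<$ refers to this order.

Let $\cM$ be the category of $X$-graded $U^{hb}\otimes S$-modules whose weights are bounded above and on which $K_i$ acts in weight $\lambda$ by $e^{(\alpha_i,\tau)}v^{(\alpha_i,\lambda)}$. A weight vector is {\em singular} if it is killed by all $E_i^{(a)}$, $a>0$. Let $M(z)$ be the Verma module generated by a singular vector $m_z$ of weight $z-\rho$. Let $M^\vee(z)$ be the dual Verma module, coinduced from $\bar U^-U^0$. Let $\cF\subset\cM$ consist of the modules with a finite Verma flag.

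The following facts are consequences of the triangular decomposition, exactly as for the deformed category $\mathcal O$ (cf.\ \cite{F}, \cite{Si}). They hold also over the localizations $S_\fp$.

(a) On the subcategory $\cM_{\le z}$ of modules with weights $\le z-\rho$, each weight space functor is represented by an object of $\cF$. These objects are projective generators of $\cM_{\le z}$. We call the summands of their finite sums {\em $z$-projective}.

(b) The category $\cF$ is closed under summands and kernels of epimorphisms. Each $M\in\cF$ has a functorial filtration with $M_{\ge z}/M_{>z}=M(z)\otimes M^{[z]}$, where $M^{[z]}$ is a free $S$-module. A three-term complex in $\cF$ is short exact if and only if it becomes so under all the functors $M\mapsto M^{[z]}$.

(c) For $M\in\cF$ and an $S$-module $B$ we have
$$
\Hom(M,M^\vee(z)\otimes B)=\Hom_S(M^{[z]},B),\qquad \Ext^1(M,M^\vee(z)\otimes B)=0.
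$$

For a reflection hyperplane $H=\{\langle\xi,\alpha^\vee\rangle=m\}$ of $W$, let $s_H$ be the reflection and put $f_H=(\alpha,\tau)+d_\alpha m\hbar$. This is the linear form which vanishes at the points $(-\xi,1)$, $\xi\in H$. Distinct hyperplanes give non-proportional forms.

(d) In weight $\lambda$, the determinant of the canonical map $M(z)\to M^\vee(z)$ is, up to a unit,
$$
\prod_{H:\ s_Hz<z}f_H^{\,\mathrm{rk}\,M(s_Hz)_\lambda}.
$$
This is the determinant formula of \cite[1.9]{DK}. Indeed, for each $\alpha\in R_+$ and $k\ge1$, that formula has the factor
$$
\frac{[k]_{v_\alpha}}{v_\alpha-v_\alpha^{-1}}\bigl(e^{(\alpha,\tau)}v_\alpha^m-e^{-(\alpha,\tau)}v_\alpha^{-m}\bigr),\qquad m=\langle z,\alpha^\vee\rangle-k,
$$
with exponent $\mathrm{rk}\,M(z-k\alpha)_\lambda$. This exponent counts the PBW monomials containing $F_\alpha$ at least $k$ times, so the fraction disappears on passing to the bases of \ref{hybrid}. The bracket is a unit unless $\ell_\alpha\mid m$, and in that case it is a unit times $f_H$.

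By (c) and (d), each $M\otimes\BK$ with $M\in\cF$ is a direct sum of simple Verma modules.

\subsection{}\label{key}
Apply the iterated braided coproduct $\mathbf U^-\to(\mathbf U^-)^{\otimes n}$, and in the $i$-th factor send $F_j$ to zero for all $j\ne i$. This gives Feigin's homomorphism $\psi$ to a ring of skew polynomials in the variables $t_i=\psi(\bar F_i)$. The coproduct is transposed to the product of $U^+$, so $\psi(\bar U^-)$ has coefficients in $\BC[v^{\pm1}]$. Inverting the $t_i$, we obtain a graded homomorphism $\psi:\bar U^-\to\BT$, where the quantum torus $\BT$ is free of rank one in every degree $\beta\in\BZ R$.

In the next lemma $\BC$ is the residue field of $S$.

{\bf Lemma.} {\em Let $u\in\bar U^-\otimes\BC$ be nonzero and homogeneous. If $um_z$ is singular in $M(z)\otimes\BC$, then $\psi(u)\ne0$.}

{\bf Proof.} Let $-\beta$ be the degree of $u$. We use induction on the height of $\beta$, for all $z$ at once. The case $\beta=0$ is clear. Otherwise choose $i$ with $\langle\beta,\alpha_i^\vee\rangle>0$.

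Adding $\ell_{\alpha_i}$ times the $i$-th fundamental weight to $z$ changes $M(z)\otimes\BC$ only by a shift of grading, and possibly by the automorphism $K_i\mapsto-K_i$, $E_i\mapsto-E_i$. So we may assume that $r=\langle z,\alpha_i^\vee\rangle$ satisfies $1\le r\le\ell_{\alpha_i}$. The singular vector $\bar F_i^rm_z$ generates a copy of $M(s_iz)\otimes A$ in $M(z)\otimes A$. The quotient $N$ is free over $A$ by \ref{hybrid}.

We claim that $N$ is stable under all $F_i^{(a)}$. The elements $E_i,F_i$ act locally nilpotently on $N[\hbar^{-1}]$. Hence Lusztig's operator $T_i$ acts on this space, compatibly with the automorphism $T_i$ of $\mathbf U$. Take a reduced expression beginning with $s_i$, and let $Y$ be the span of the PBW monomials of $\bar U^-$ not involving $\bar F_i$. Then $T_i^{-1}Y$ is the analogous span for the reduced expression obtained by deleting the first letter and appending a letter at the end. Therefore
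$$
N=YN_0=(T_i^{-1}Y)N_0,\qquad N_0=\sum_{a<r}A\bar F_i^am_z.
$$
For $a<\ell_{\alpha_i}$ the elements $\bar F_i^a$ and $F_i^{(a)}$ differ by a unit of $A$. So $T_iN_0=N_0$, and hence $T_iN=N$. Now $T_i$ takes $E_i^{(a)}$ to $F_i^{(a)}$, up to a unit and a power of $K_i$, and the claim follows. By \ref{lift} in rank one, $N\otimes\BC$ has no nonzero singular vector of a weight $\lambda$ with $\langle\lambda,\alpha_i^\vee\rangle<0$.

Put $k=\langle z-\beta,\alpha_i^\vee\rangle$ and $c=\max(k,0)$, so that $c<r$. The vector $\bar F_i^cum_z$ is nonzero by \ref{hybrid}. It is singular, being the image of the singular vector $\bar F_i^cm_{z-\beta}$. Its weight takes the value $-|k|-1$ on $\alpha_i^\vee$, so it vanishes in $N\otimes\BC$. Thus
$$
\bar F_i^cu=u'\bar F_i^r,
$$
where $u'm_{s_iz}$ is a nonzero singular vector of $M(s_iz)\otimes\BC$. Since $c<r$, induction applies to $u'$, and $t_i^c\psi(u)=\psi(u')t_i^r\ne0$. $\square$

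\subsection{}\label{V}
Fix representatives $\nu$ of $X/\BZ R$ and put
$$
\BV M=\bigoplus_\nu(\BT\otimes_{\bar U^-}M)_\nu .
$$
This functor is right exact, commutes with base change, is exact on $\cF$, and sends each Verma module to $S$.

Let $\cL$ be the category of free $S$-modules $L$ of finite rank equipped with a decomposition $L\otimes\BK=\bigoplus_{z\in X}L^z$. Its morphisms are the $S$-linear maps which respect the decompositions. The isotypic decomposition of $M\otimes\BK$ makes $\BV$ a functor $\cF\to\cL$. For $L=\BV M$ we have $\BV(M_{\ge z})=L\cap\bigoplus_{y\ge z}L^y$. So the modules $M^{[z]}$, and with them the exact sequences of $\cF$, can be read off in $\cL$.

{\bf Corollary.} (i) {\em For $M,M'\in\cF$ and any $S$-module $B$, the functor $\BV$ is injective on $\Hom(M,M'\otimes B)$.}

(ii) {\em The functor $\BV:\cF\to\cL$ is fully faithful.}

(iii) {\em If $P$ is $z$-projective, then the image of $\BV P$ in $(\BV P)^z$ is a free $S$-module.}

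{\em Statements} (i) {\em and} (ii) {\em hold also over every $S_\fp$.}

{\bf Proof.} Let $P$ be $z$-projective and $y\le z$. Consider the map of free modules of finite rank
\begin{equation}\label{split}
\Hom(P,M(y))\to\Hom_S(\BV P,S).
\end{equation}
Its formation commutes with tensoring $M(y)$ by any $B$. The image of a nonzero map $P\to M(y)\otimes\BC$ contains a nonzero singular vector. By \ref{key}, the map \eqref{split} is therefore injective modulo the maximal ideal, and so it is split injective.

This proves (i) for $M=P$ and $M'=M(y)$. The general case follows by writing $M$ as a quotient of some $P$ and using induction on a Verma flag of $M'$. Over $\BK$ the functor $\BV$ is clearly fully faithful, so (ii) follows from (i) with $B=\BK/S$. The same arguments work over $S_\fp$.

Finally, take $y=z$. The transpose of \eqref{split} maps $\BV P$ onto a free module, and over $\BK$ it is the projection to $(\BV P)^z$. This gives (iii). $\square$

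\subsection{}\label{local}
{\bf Lemma.} {\em Let $\fp\subset S$ be a prime of height one. The essential image of $\BV$ over $S_\fp$ consists of the direct sums of objects of rank one and, if $\fp=(f_H)$, of the objects
$$
\{(a,b)\in S_\fp^2\mid a\equiv b\bmod\fp\}
$$
whose two coordinates have degrees $z$ and $s_Hz\ne z$.}

{\bf Proof.} We work over $S_\fp$, with residue field $\kappa$, and put $B=\BK/S_\fp$. A Verma module has no self-extensions. For $y\ne z$, statements (c) and (d) of \ref{O} give
$$
\Ext^1(M(y),M(z))=\Hom(M(y),M(z)\otimes B)=\Hom(M(y),J),
$$
where $J$ is the kernel of $M(z)\otimes B\to M^\vee(z)\otimes B$. The length of a weight space of $J$ is the valuation of the corresponding determinant. Hence $J=0$ unless $\fp=(f_H)$ and $s_Hz<z$.

In the remaining case these lengths are the weight multiplicities of $M(s_Hz)$. A nonzero highest vector of $J$ generates a quotient of $M(s_Hz)\otimes\kappa$, and this module is simple by (d). So $J\cong M(s_Hz)\otimes\kappa$.

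Thus the only nonzero extension groups are $\Ext^1(M(s_Hz),M(z))=\kappa$. Putting a matrix over $\kappa$ in normal form, we see that a module with a Verma flag is a sum of Verma modules and of nonsplit extensions of $M(s_Hz)$ by $M(z)$.

Such an extension is the pullback of $M(z)\otimes\BK\to M(z)\otimes B$ along a nonzero map $g:M(s_Hz)\to J$. By \ref{V}(i), $\BV g$ is a nonzero element of $f_H^{-1}S_\fp/S_\fp$. So $\BV$ takes the extension to the stated object of rank two. $\square$

\medskip
For $M\in\cF$, consider the projection of $M\otimes\BK$ onto the components indexed by one $W$-orbit. By the proof above it preserves every $M_\fp$, so it preserves $M$. Hence $\cF$ and $\cM$ are direct sums of subcategories $\cF(x)$ and $\cM(x)$, $x\in\oC\cap X$.

\subsection{}\label{image}
Return to the situation of \ref{rescale}. Identify $S$ with $S'$ by $(\tau,\hbar)\mapsto(\phi\tau,\hbar)$, and identify $Wx$ with $W'\phi x$. The ideals $(f_H)$ then correspond. The map $\phi$ is rational, since it matches the vertices of alcoves, so we may also take corresponding total orders.

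{\bf Proposition.} {\em The categories $\cF(x)$ and $\cF'(\phi x)$ have the same essential image in $\cL$.}

{\bf Proof.} By symmetry it is enough to show that each $L=\BV'M'$ lies in the image of $\BV$. We use induction on the rank. Let $z$ be maximal with $L^z\ne0$. The module $L_0=L\cap L^z=\BV'(M'_{\ge z})$ is free, and $L/L_0\cong\BV\bar M$ by induction. Choose an exact sequence
$$
0\to M_1\to P\to\bar M\to0
$$
in $\cF(x)$ with $P$ a $z$-projective module.

It suffices to lift the induced map $g:\BV P\to L/L_0$ to a morphism $\BV P\to L$ in $\cL$. Indeed, by \ref{V}(ii) the restriction $\BV M_1\to L_0$ of a lift comes from a map $M_1\to M(z)\otimes L_0$. The pushout $M$ of our sequence along this map satisfies $\BV M\cong L$.

A lift exists over $S_\fp$ for every $\fp$ of height one. To see this, apply \ref{local} to both quantum groups. It gives $L_\fp\cong\BV M$ for some module $M$ with a Verma flag over $S_\fp$. We have $M/M_{\ge z}\cong\bar M_\fp$ by \ref{V}(ii), and $P_\fp\to\bar M_\fp$ lifts to $M$ by projectivity.

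The projection $L\to L^z$ induces a map $\gamma:L/L_0\to L^z/L_0$. Write $pr$ for the projection $\BV P\to(\BV P)^z$. A lift of $g$ is the same as an $S$-linear map $g^z:pr(\BV P)\to L^z$ such that $g^z\circ pr\equiv\gamma g$ modulo $L_0$. The local lifts show that $\gamma g$ vanishes on the kernel of $pr$, because $\BK/S$ embeds in $\prod_\fp\BK/S_\fp$. Since $pr(\BV P)$ is free by \ref{V}(iii), the map $g^z$ exists. $\square$

\subsection{}
{\bf Proof of Theorem \ref{rescale}.} By \ref{V} and \ref{image} there is an $S$-linear equivalence of exact categories $\cF(x)\cong\cF'(\phi x)$, compatible with the functors $M\mapsto M^{[z]}$.

Now $\cM(x)$ is the category of left exact $S$-linear contravariant functors on $\cF(x)$ which vanish on $M(y)$ for large $y$. Indeed, for a fixed bound $z$, both the modules and these functors amount to linear functors on the $z$-projective objects. So we obtain an equivalence $\cM(x)\cong\cM'(\phi x)$. It matches the Verma modules and, by \ref{O}(c), the modules $M^\vee(z)\otimes A$. In view of \ref{lift}, it remains to describe $\cG(x)$ in these terms.

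Restriction from lattices to $\cM$ is fully faithful, since the two forms of $\mathbf U$ agree after inverting $\hbar$. The only singular vectors of $\nabla_z\otimes\BC$ are the highest ones. So $\nabla_z$ embeds in $M^\vee(z)\otimes A$ with torsion-free cokernel. Thus $\nabla_z$ is the $\hbar$-saturation of the image of $M(z)$ in $M^\vee(z)\otimes A$, and the equivalence takes it to $\nabla'_{\phi z}$.

Next let $0\to V\to N\to V'\to0$ be exact in $\cM$, where $V,V'$ are lattices and $S$ acts on $N$ through $A$. The sequence splits after inverting $\hbar$, by complete reducibility. So $N$ is the pullback of $V[\hbar^{-1}]\to V[\hbar^{-1}]/V$ along a graded $U^{hb}$-map $V'\to V[\hbar^{-1}]/V$. This map is $U_A$-linear by \ref{lift}, so $N$ is a lattice.

Consequently $\cG(x)$ consists of those objects of $\cM(x)$ on which $S$ acts through $A$ and which have a finite filtration by the $\nabla_z$. The equivalence preserves this description. $\square$

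\section{Right cells and tensor ideals.}

\subsection{}\label{three}
Choose a prime $N>\max(h,3)$. Let $q''$ be a root of unity whose square has order $N\ell$. The reflection hyperplanes for $(\fg,q'')$ are those for $(\fg,q)$, dilated by $N$. By \ref{rescale}, every block for $(\fg,q)$ is equivalent to a block for $(\fg,q'')$.

Let $\fg'$ be the Lie algebra with root system $R_q\subset X_\BR$, and let $q'$ have order $N$. The pair $(\fg',q')$ satisfies $(*)$. It has the same reflection hyperplanes as $(\fg,q'')$, and $X'\subset X$. So its principal block is equivalent to the regular block of $x_0=\rho'$ for $(\fg,q'')$.

We identify the three affine Weyl groups. All these equivalences preserve the labels $w(z)$.

\subsection{}\label{char}
{\bf Proposition.} {\em For every $q$ and $z\in X_{++}$ we have $\ch Q_z=\chi(b_z)$. For the pair $(\fg,q'')$ we have moreover $\theta^*Q_z\cong Q_{w(z)x_0}$.}

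{\bf Proof.} By \ref{three} it is enough to treat $(\fg,q'')$. For the block of $x_0$ the formula follows from \ref{soergel} and \ref{three}.

Let $z\in Wx$. The character of $\theta^*Q_z$ lies in $\chi(\BZ[W]c_{w_x}e^{x_0})$. Hence $\theta^*Q_z$ is a sum of modules $Q_{wx_0}$ with $w$ longest in $wW_x$. For each of them,
$$
\ch\theta Q_{wx_0}=|W_x|\chi(b_{wx})\ne0.
$$
On the other hand $\theta\theta^*Q_z$ is a sum of $|W_x|$ copies of $Q_z$. So each $\theta Q_{wx_0}$ is a sum of copies of $Q_z$, and their number is a positive multiple of $|W_x|$. Thus there is exactly one summand, and $\ch Q_z=\chi(b_{wx})$. Comparing highest weights gives $wx=z$. $\square$

\subsection{}\label{gallery}
The next lemma takes the place of wall-crossing.

{\bf Lemma.} {\em Let $x,x'\in\oC\cap X$ and let $s_1,\dots,s_k$ be simple reflections of $W$. There exists $f\in\BZ[X]^{W_f}$ such that $fe^x$ is a sum of terms
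$$
c_{w_x}c_{s'_1}\cdots c_{s'_j}e^y\qquad(s'_i\mbox{ simple},\ y\in\oC\cap X),
$$
one of which is $c_{w_x}c_{s_1}\cdots c_{s_k}e^{x'}$.}

{\bf Proof.} Let $\tilde W\supset W$ be generated by the reflections in all hyperplanes $\langle\xi,\alpha^\vee\rangle\in\BZ$. Choose an alcove $\tilde C\subset C$ of $\tilde W$ with $x$ in its closure, and put $D=\{d\in\tilde W\mid d\tilde C\subset C\}$. Let $d\in D$, and let $t$ be the reflection in a wall of $\tilde C$. There are two possibilities.

(1) We have $dt\in D$. Then $d(1+t)$ is a sum of two elements of $D$.

(2) The common face of $d\tilde C$ and $dt\tilde C$ lies in a wall of $C$. Then $s=dtd^{-1}$ is a simple reflection of $W$, and $d(1+t)=c_sd$.

Let $\sigma$ be the sum of all elements of the stabilizer $\tilde W_x$. Then $\sigma=c_{w_x}\sum_{d\in D\cap\tilde W_x}d$. Consider an element
$$
\sigma(1+t_1)\cdots(1+t_m)e^{y_0},
$$
where the $t_i$ are reflections in walls of $\tilde C$ and $y_0\in X$ lies in the closure of $\tilde C$. Expanding from left to right by (1) and (2), we write it as a sum of terms of the required form. It is invariant under $\tilde W_x$, which is the conjugate of $W_f$ by the translation through $x$. So it equals $fe^x$ with $f\in\BZ[X]^{W_f}$.

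It remains to choose the $t_i$ and $y_0$. The steps $d\mapsto dt$ of type (1) connect all elements of $D$, because $C$ is convex. Starting at $d=1$, walk to an alcove with a face in the wall of $s_1$ and make a step of type (2) there. Do the same for $s_2,\dots,s_k$. Finally walk to an alcove $d\tilde C$ whose closure contains $x'$, and take $y_0=d^{-1}x'$. $\square$

\subsection{}\label{order}
{\bf Proposition.} {\em Let $z,z'\in X_{++}$. Then $Q_{z'}$ is a summand of $Q_z\otimes T$ for some $T\in\cQ$ if and only if $w(z')\le_Rw(z)$.}

{\bf Proof.} Let $z\in Wx$ and $z'\in Wx'$, where $x,x'\in\oC$. For $f\in\BZ[X]^{W_f}$, Proposition \ref{char} gives
\begin{equation}\label{mult}
f\cdot\ch Q_z=|W_x|^{-1}\chi\bigl(c_{w(z)}(fe^x)\bigr).
\end{equation}
The element $fe^x$ is a combination of elements $ae^y$ with $a\in W$ and $y\in\oC$. Each $c_{w(z)}a$ is a combination of the $c_w$ with $w\le_Rw(z)$. By \ref{KL} and \ref{char}, only characters $\ch Q_{z'}$ with $w(z')\le_Rw(z)$ can occur in \eqref{mult}.

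Conversely, suppose that $c_{w(z')}$ occurs in $c_{w(z)}c_{s_1}\cdots c_{s_k}$, and take $f$ from \ref{gallery}. Since $c_{w(z)}c_{w_x}=|W_x|c_{w(z)}$, the right side of \eqref{mult} is a sum of terms $\chi(c_{w(z)}c_{s'_1}\cdots c_{s'_j}e^y)$. Each is a nonnegative combination of indecomposable tilting characters, by \ref{KL} and \ref{char}. The distinguished term contains $\ch Q_{z'}$. Writing $f=\ch T-\ch T'$ with $T,T'\in\cQ$, we conclude that $Q_{z'}$ is a summand of $Q_z\otimes T$. $\square$

\subsection{}\label{cells}
We recall the facts about cells that we need.

(a) The map $w\mapsto O_w$ induces a bijection from two-sided cells to nilpotent orbits, and $\dim O_w=|R|-2a(w)$. Here $a$ is Lusztig's function, and $a(w_x)$ is the length of $w_x$ \cite{L1}.

(b) Each two-sided cell meets $W^f$ in exactly one right cell \cite{LX}. Each right cell contains a distinguished involution $d$, and $c_d$ occurs in $c_d^2$ \cite{L1}.

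(c) The inclusion $O_{w'}\subset\oO_w$ is equivalent to $w'\le_{LR}w$. For $w,w'\in W^f$ it is also equivalent to $w'\le_Rw$. See \cite{B2}, and \cite[\S5.1]{CEO} for the latter form.

{\bf Lemma.} {\em Let $x\in\oC\cap X$. The orbits $O_{w(z)}$ with $z\in Wx\cap X_{++}$ are exactly the orbits contained in $\oO_{w_x}$.}

{\bf Proof.} One inclusion follows from $w(z)\le_Lw_x$. Conversely, take an orbit in $\oO_{w_x}$, and let $d$ be the distinguished involution of the corresponding right cell in $W^f$. Then $c_d$ occurs in some product $c_ac_{w_x}c_b$. By positivity it occurs in $c_dc_ac_{w_x}c_b$. Hence some $c_w$ occurring in $c_dc_ac_{w_x}$ satisfies $d\le_Rw$. We also have $w\le_Rd$, so $w\in W^f$ and $O_w=O_d$. Since $w$ is longest in $wW_x$, it equals $w(z)$ for $z=wx\in X_{++}$. $\square$

\subsection{}
{\bf Proof of the Main Theorem, parts (i) and (ii).} Part (i) follows from \ref{order} and \ref{cells}(c). It shows that tensor ideals correspond to the downward closed subsets of $\{O(\lambda)\mid\lambda\in X_+\}$.

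Apply Lemma \ref{cells} to the point $x=W\rho\cap\oC$. It shows that this set contains every orbit in $\oO_q$, and that $O(0)\subset\oO_q$. As $Q(0)$ is the unit object, part (i) gives $O(\lambda)\subset\overline{O(0)}$ for all $\lambda$. So no other orbits occur, and (ii) follows. The formula for $\dim O_q$ is a consequence of \ref{cells}(a). $\square$

\section{Ideals of complexes and of morphisms.}

\subsection{}\label{additive}
Put $\cK=K^b(\cQ)$ and $\cK_Z=K^b(\cQ_Z)$. Each complex is homotopy equivalent to a unique {\em minimal} complex, whose differentials lie in the radical of $\cQ$. It belongs to $\cK_Z$ exactly when the terms of this minimal complex belong to $\cQ_Z$.

For an orbit $O\subset\cN$, let $Z(O)$ be the union of the orbits whose closure does not contain $O$. Write $\Hom_O$ for morphisms in the Verdier quotient $\cK/\cK_{Z(O)}$. The following three properties make no reference to the tensor product, and this allows us to move them from one root of unity to another.

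{\bf Proposition.} (a) {\em The radical of $\cQ$ is nilpotent.}

(b) {\em There is $n_0$ such that $\Hom_O(T[j],P)=0$ for all $j>n_0$, $T\in\cQ$ and $P\in\cQ_{\oO}$.}

(c) {\em If $Y\in\cK$ does not lie in $\cK_{Z(O)}$, then $\Hom_O^\bullet(P,Y)\ne0$ for some $P\in\cQ_{\oO}$.}

\subsection{}\label{known}
We first state what is known under $(*)$. For $Y\in\cK$ let $\supp Y\subset\cN$ be its support variety over the small quantum group. Let $\pi:\tilde\cN\to\cN$ be the Springer resolution. Let $\cD=D^b\mathrm{Coh}^{G\times{\mathbb G}_m}(\tilde\cN)$, with grading shift $(1)$.

(1) By \cite{ABG} there is a triangulated functor $\Psi:\cD\to K^b(\cQ(\rho))$ such that $\Psi({\mathcal O})=\one$, $\Psi(\cE(1))=\Psi(\cE)[1]$ and
$$
\Hom(\Psi\cE,\Psi\cE')=\bigoplus_j\Hom(\cE,\cE'(-j)[j]).
$$
It identifies $\Ext$-groups on $\tilde\cN$ with those over the small quantum group, so $\supp\Psi\cE=\pi(\supp\cE)$.

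(2) By \cite{B1} we have $Q_{w\rho}=\Psi(\cE_w)$, where the $\cE_w$ are irreducible exotic sheaves, and $\supp Q_{w\rho}=\oO_w$. The nonzero complexes $\pi_*\cE_w$ are pairwise non-isomorphic irreducible $G$-equivariant perverse coherent sheaves on $\cN$.

(3) The thick tensor ideals of $\cK$ are the subcategories $\{Y\mid\supp Y\subset Z\}$. See \cite[Corollary 7.7.2]{BKN}, together with \cite{Co} and \cite{Gr}. The result is stated there for modules. This amounts to the same, since a nonzero ideal contains the projective modules, and modulo these every complex is isomorphic to a module. By (2), the ideal attached to $Z$ is $\cK_Z$.

\subsection{}
{\bf Proof of Proposition \ref{additive}.} There are finitely many blocks, and each statement can be checked block by block. Put $Z=Z(O)$. We begin with the principal block under $(*)$.

(a) By (1) and (2), the spaces $\Hom(Q_{w\rho},Q_{w'\rho})$ are nonnegatively graded by $j$, and the radical is the part of positive degree. Under the equivalence of \cite{AB}, the $\cE_w$ become the irreducible antispherical perverse sheaves. Their $\Ext$-groups have Poincar\'e polynomials $\sum_yn_{y,w}n_{y,w'}$, where the $n_{y,w}$ are the antispherical Kazhdan--Lusztig polynomials. These have degree at most $|R_+|$ by \cite[\S4]{CEO}. So $j\le|R|$, which gives (a).

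(b) By rigidity, it is enough to show that
\begin{equation}\label{finite}
\bigoplus_{w\in W^f,\ O_w=O}\Hom^\bullet_O(\one,Q_{w\rho})
\end{equation}
is finite dimensional. Let $\cD_Z\subset\cD$ consist of the complexes supported over $Z$. By \ref{known}, $\Psi(\cD_Z)$ lies in the principal block of $\cK_Z$ and generates it.

Consider the functor $\varinjlim\Hom(-,\Psi\cE')$, where the limit is taken over the maps $\cE_w\to\cE'$ with cone in $\cD_Z$. By (1) it vanishes on $\Psi(\cD_Z)$, hence on $\cK_Z$. So it equals $\Hom_O(-,Q_{w\rho})$. In other words, formula (1) passes to the Verdier quotients.

Morphisms in $\cD/\cD_Z$ are computed over the open set $\cN\setminus Z$. Therefore $\Hom_O^\bullet(\one,Q_{w\rho})$ is the $G$-equivariant cohomology of $\pi_*\cE_w$ on this set. By (2), the restriction of $\pi_*\cE_w$ is either zero or a shift of an irreducible equivariant vector bundle on $O$, and each bundle occurs at most once.

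Take $e\in O$, and let $\mathfrak u$ be the Lie algebra of the unipotent radical of its stabilizer $G_e$. The bundle attached to an irreducible representation $V$ of $G_e$ has equivariant cohomology
$$
H^\bullet(G_e,V)=(H^\bullet({\mathfrak u})\otimes V)^{G_e}.
$$
So the dimension of \eqref{finite} is at most $\dim H^\bullet({\mathfrak u})$.

(c) Let $P$ be an indecomposable tilting module with orbit $O$. By (3), the ideal generated by $Y$ contains $P$. Hence $Y\otimes P^*\notin\cK_Z$, for otherwise $P\otimes P^*$, and with it $P$, would lie in $\cK_Z$. So $\Hom_O^\bullet(P',Y\otimes P^*)\ne0$ for some term $P'$ of the complex $Y\otimes P^*$. By adjunction $\Hom_O^\bullet(P'\otimes P,Y)\ne0$, and $P'\otimes P\in\cQ_{\oO}$.

\medskip
Now let $q$ be arbitrary. By \ref{three}, the three statements hold for the block of $x_0$ for $(\fg,q'')$. It suffices to deduce them for the other blocks of this pair.

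The functors $\theta$ and $\theta^*$ preserve all tensor ideals, so they induce biadjoint functors on the quotients. By \ref{char}, the faithful functor $\theta^*$ takes distinct indecomposable modules to distinct indecomposable modules with the same orbits. So it preserves the radical, which gives (a). It also preserves minimal complexes, so $Y\notin\cK_Z$ implies $\theta^*Y\notin\cK_Z$. This gives (c) by adjunction. Finally, each $T$ is a summand of $\theta\theta^*T$, which gives (b) by adjunction. $\square$

\subsection{}\label{duflo}
A {\em tensor ideal of morphisms} is an ideal of the additive category $\cQ$ which is stable under tensoring with objects. Fix an orbit $O\subset\oO_q$.

Consider the tensor ideals of morphisms which contain the identity of no indecomposable module outside $\cQ_{Z(O)}$. Their sum $\cJ$ has the same property, because the endomorphism rings of indecomposable modules are local. Modulo the maps factoring through $\cQ_{Z(O)}$, the ideal $\cJ$ lies in the radical.

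Put $\cA=\cQ/\cJ$, and let $\cP$ be the image of $\cQ_{\oO}$ in $\cA$. By the maximality of $\cJ$ and part (i) of the Main Theorem, every nonzero tensor ideal of morphisms in $\cA$ contains the identities of all objects of $\cP$.

{\bf Lemma.} {\em Let $d:T\to P$ be a morphism in $\cA$ with $P\in\cP$. If $d$ is not a split epimorphism, then $gd=0$ for some nonzero endomorphism $g$ of $P$.}

{\bf Proof.} Let $f:\one\to P'$ be nonzero, with $P'\in\cP$. The tensor ideal generated by $f$ contains every map from $\one$ to an object of $\cP$. Any map with source $\one$ in this ideal factors through $f$. So the functor $\Hom_\cA(\one,-)$ on $\cP$ is simple. It is therefore isomorphic to $\Hom_\cA(P_1,-)/\mathrm{rad}$ for an indecomposable $P_1$.

The duality of \ref{basic} preserves $\cJ$ and fixes $P_1$. Hence $\Hom_\cA(-,\one)\cong\Hom_\cA(-,P_1)/\mathrm{rad}$ on $\cP$. Composition shows that these two functors are dual to each other. Evaluating them on $T\otimes P^*$ gives
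$$
\Hom_\cA(T,P)\cong\Hom_\cA(P,T)^*,
$$
naturally in $T$. By assumption $\Hom_\cA(P,T)\to\Hom_\cA(P,P)$ is not surjective. So $\Hom_\cA(P,P)\to\Hom_\cA(T,P)$ is not injective. $\square$

\subsection{}
{\bf Proof of the Main Theorem, part (iii).} The ideals $\cK_Z$ are distinct by part (ii). Let $\cI\subset\cK$ be a thick tensor ideal, and write $\cI\cap\cQ=\cQ_{Z_0}$. Then $\cK_{Z_0}\subset\cI$. Suppose that some minimal complex $Y\in\cI$ does not lie in $\cK_{Z_0}$.

A term of $Y$ has an indecomposable summand whose orbit is not in $Z_0$. In the closure of that orbit, choose a minimal orbit $O$ outside $Z_0$, and put $Z=Z(O)$. Then
$$
Y\notin\cK_Z,\qquad Z\cap\oO=\oO\setminus O\subset Z_0.
$$
By \ref{additive}(c) there is an indecomposable $P$ with orbit $O$ such that $D=Y\otimes P^*$ does not lie in $\cK_Z$. We will show that $P\in\cI$, which is a contradiction.

Complete the coevaluation map to a triangle
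$$
F\stackrel{\xi}{\longrightarrow}\one\longrightarrow D\otimes D^*\longrightarrow F[1].
$$
We have $\xi\otimes D=0$, because $D\to D\otimes D^*\otimes D$ is split injective.

The image of $D$ in $K^b(\cA)$ is represented by a nonzero minimal complex with terms in $\cP$. Apply \ref{duflo} to the differential entering its last nonzero term. We obtain a nonzero morphism $g$ of $\cA$ which factors through a shift of $D$, so that $\xi\otimes g=0$. The morphisms $g'$ of $\cA$ with $\xi\otimes g'=0$ in $K^b(\cA)$ thus form a nonzero tensor ideal. This ideal contains the evaluation $ev:P^*\otimes P\to\one$.

It follows that $\eta=\xi\otimes ev$ is represented in $\cK$ by a chain map to $\one$ whose only component lies in $\cJ$. The $m$-th tensor power of this component is a composition of $m$ maps from $\cJ$. By \ref{additive}(a) it factors through $\cQ_Z$ for large $m$.

Let $F'$ be the source of $\eta^{\otimes m}$. In $\cK/\cK_Z$ the map $\eta^{\otimes m}$ vanishes on the subcomplex formed by the terms of $F'$ of degree $\ge0$. So it factors through the quotient complex $F''$, whose terms have negative degree. Then $P\otimes\eta^{\otimes mk}$ factors through a map
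$$
P\otimes(F'')^{\otimes k}\to P
$$
whose source has terms of degree $\le-k$. By \ref{additive}(b), this map is zero in $\cK/\cK_Z$ for $k>n_0$.

Now pass to the quotient of $\cK$ by the ideal generated by $\cI$ and $\cK_Z$. There $\xi$ is invertible, since $D\in\cI$. Hence $P\otimes ev^{\otimes mk}=0$. But this map is a split epimorphism onto $P$. So $P$ lies in the ideal generated by $\cI$ and $\cK_Z$.

Finally, the complexes $Y'$ with $Y'\otimes P^*\otimes P\in\cI$ form a thick tensor ideal. It contains $\cI$, and it contains $\cK_Z$ because $Z\cap\oO\subset Z_0$. So it contains $P$. As $P$ is a summand of $P\otimes P^*\otimes P$, we get $P\in\cI$. $\square$

\subsection{}
{\bf Proof of the Main Theorem, part (iv).} A proper ideal, of objects or of morphisms, is {\em prime} if it can contain a tensor product only by containing one of the factors. We use \cite[Theorem 2.3.2]{CEO}. It applies to a rigid braided Karoubian category with finite dimensional $\Hom$-spaces, $\mathrm{End}(\one)=\BC$ and nilpotent radical. It states that $\cJ\mapsto\{T\mid\mathrm{id}_T\in\cJ\}$ is a bijection from prime tensor ideals of morphisms to prime tensor ideals of objects. By \ref{additive}(a), this applies to $\cQ$.

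Since any $P$ is a summand of $P\otimes P^*\otimes P$, the ideal generated by $T\otimes T'$ is the intersection of the ideals generated by $T$ and by $T'$. By parts (i) and (ii), $\cQ_Z$ is therefore prime exactly when $\oO_q\setminus Z$ has a unique minimal orbit. So the prime ideals are the $\cQ_{Z(O)}$ with $O\subset\oO_q$. $\square$

\subsection{}
{\em Remark.} The proofs in \ref{gallery} and \ref{order} use only the formal properties listed in \ref{KL} and the formula $\ch Q_z=\chi(b_z)$. These properties hold for the $p$-canonical basis \cite{JW}. With that basis, the formula holds for a simply connected simple algebraic group in any characteristic $p$ \cite{RW}. Hence Proposition \ref{order} is valid for such a group, for every $p$, with $\le_R$ replaced by the right $p$-cell order. For $p>h$ this was proved in \cite{AHR}.

\end{document}
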